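\documentclass[3p]{elsarticle}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}
\newproof{proof}{Proof}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}

\begin{document}
\title{On the neighbour sum distinguishing total chromatic number\\ of graphs with large maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A proper total colouring of a graph $G$ with integers $1,2,\ldots,k$ is neighbour sum distinguishing if adjacent vertices have different sums, where the sum at a vertex comprises its own colour and the colours of its edges. Pil\'sniak and Wo\'zniak conjectured that $k=\Delta(G)+3$ always suffices, while the best general bound known so far is $\Delta(G)+O(\sqrt{\Delta(G)})$. We prove that $\chi'(G)+3$ colours suffice for every graph of sufficiently large maximum degree. For large degrees this settles the conjecture for all graphs of Class~1, and it gives the bound $\Delta(G)+4$, one more than conjectured, for all the remaining graphs.
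\end{abstract}

\maketitle

\section{Introduction}
\emph{Adjacent vertices of a graph may well have equal degrees, but suitable weights can tell them apart.}
The study of such weightings goes back to the irregularity strength of Chartrand et al.~\cite{Chartrand}. Its best known local variant is the \emph{1--2--3 Conjecture} of Karo\'nski, {\L}uczak and Thomason~\cite{KLT}, now a theorem of Keusch~\cite{Keusch}. Flandrin et al.~\cite{Flandrin} asked the same question for proper edge colourings, and Bonamy and Przyby{\l}o~\cite{BP} showed that $\Delta+1$ colours then suffice for planar graphs with $\Delta\geq 28$ and no isolated edges.

This paper concerns \textbf{total} colourings. Let $G=(V,E)$ be a finite simple graph. A colouring $f:V\cup E\to[k]=\{1,\ldots,k\}$ is \emph{proper} if adjacent or incident elements receive different colours. The \emph{sum} at a vertex $v$ is $f(v)+\sum_{e\ni v}f(e)$. The least $k$ admitting a proper total colouring with different sums at adjacent vertices is the \emph{neighbour sum distinguishing total chromatic number} $\chi''_\Sigma(G)$. Pil\'sniak and Wo\'zniak~\cite{PW} proposed the following bound, which is attained by complete graphs of odd order at least three.

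\begin{conjecture}\label{conj}
Every graph $G$ satisfies $\chi''_\Sigma(G)\leq\Delta(G)+3$.
\end{conjecture}

They verified it for complete, bipartite and subcubic graphs. Many later results concern sparse graphs, see e.g.~\cite{HP}, and in terms of the colouring number it is known that $\chi''_\Sigma(G)\leq\Delta(G)+\lceil\frac53{\rm col}(G)\rceil$, see~\cite{PCN}. For arbitrary graphs, Loeb, Przyby{\l}o and Tang~\cite{LPT} proved that $\chi''_\Sigma(G)\le(1+o(1))\Delta(G)$. The strongest published general bound is due to Przyby{\l}o~\cite{P95}.

\begin{theorem}
If $\Delta(G)$ is sufficiently large, then $\chi''_\Sigma(G)\leq\Delta(G)+95\sqrt{\Delta(G)}$.
\end{theorem}

Our main result, Theorem~\ref{main} below, states that $\chi''_\Sigma(G)\le\chi'(G)+3$ for large $\Delta(G)$. By Vizing's theorem, the error term $95\sqrt{\Delta(G)}$ may thus be replaced with $4$. Moreover, Conjecture~\ref{conj} holds for all graphs of large maximum degree that are of Class~1, i.e., satisfy $\chi'(G)=\Delta(G)$. These include almost all graphs~\cite{EW} and all $d$-degenerate graphs with $\Delta\geq 2d$~\cite{Vizing}. For graphs of Class~2 we fall one colour short, and we do not prove the conjecture for them.

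The result also bears on two weaker problems. The best published general bound on the ordinary total chromatic number that we know of is $\Delta+10^{26}$, by Molloy and Reed~\cite{MR}; see~\cite{CFS} for recent progress on dense graphs. Coker and Johannson~\cite{CJ} showed that $\Delta+O(1)$ colours suffice to distinguish neighbours by \emph{sets} of colours. For large $\Delta$, Theorem~\ref{main} brings both constants down to $4$.

Our repairs of sums resemble the method of dynamical list modifications of Bonamy and Przyby{\l}o~\cite{BP}, a simple form of which is used in Claim~\ref{medium}. To repair the sum at a vertex $u$, one lists the possible changes of edges at $u$, successively deletes those that would do harm at the other ends, and checks that the surviving ones still give $u$ enough different sums. In a planar graph the lists stay long because $u$ can be chosen with neighbours of small degree. A general graph has no such neighbours. We create a random set of vertices that can absorb a change of their sums, and repair through them. This works only for a sparse set of conflicts, so most of the colouring is first produced by a random rounding procedure.

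Several other ingredients have precedents. Recolouring an edge that clashes with a vertex colour is the device of~\cite{MR}. Our rounding procedure combines the normalisation used by Ezra et al.~\cite{EFGT} in contention resolution with a reduction to locally tree-like instances in the spirit of~\cite{KLSST,MMN}. Missing colours are also randomised by flipping alternating paths in~\cite{FM}.

\section{Main result}
\begin{theorem}\label{main}
There is a constant $\Delta_0$ such that every graph $G$ with $\Delta(G)\geq\Delta_0$ satisfies $\chi''_\Sigma(G)\leq\chi'(G)+3$.
\end{theorem}

From now on $G$ is a fixed graph, $k=\chi'(G)$ is sufficiently large, and $s_i=k+i$ for $i=1,2,3$. Set
$$L=\ln k,\quad \rho=L^{-3},\quad \eta=L^{-7},\quad \theta=\tfrac1{100},\quad J=\lceil 3000\ln L\rceil,\quad \varepsilon=(1-\theta)^J,$$
so that $L^{-31}\le\varepsilon\le L^{-30}$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

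A vertex $v$ is \emph{small} if $d(v)<k/4$, \emph{large} if $d(v)>(1-\eta)k$, and \emph{medium} otherwise. Given a proper edge colouring with colours from $[k]$, we write $A(v)$ for the set of colours missing at $v$ and $\sigma(v)$ for the sum of the colours present at $v$.

The colours $s_1,s_2$ shall make room for the vertex colours, and $s_3$ shall separate the sums of large vertices. The sums of medium and small vertices are set aside until the end.

\section{Random Tools}

\begin{lemma}\label{conc}
Let $X=\sum_i X_i$, where the $X_i\in[0,h]$ are functions of independent random variables, each of which influences at most $r$ of the $X_i$. Then with probability at least $1-2e^{-L^2}$ we have $|\sqrt X-\sqrt{\Ex X}|\le L\sqrt{rh}$, and in particular $X\le 2\Ex X+2L^2rh$.
\end{lemma}
\begin{proof}
This is a form of the read-$r$ Chernoff bound~\cite{GLSS}. Let $h=1$. Finner's inequality~\cite{Finner} gives $\Ex e^{\lambda X/r}\le\prod_i(\Ex e^{\lambda X_i})^{1/r}\le\exp(\mu(e^\lambda-1))$ for real $\lambda$, where $\mu=\Ex X/r$. Hence either tail of $X/r$ beyond $a$ has probability at most $\exp(-a\ln(a/\mu)+a-\mu)\le\exp(-(\sqrt a-\sqrt\mu)^2)$.$~\blacksquare$
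\end{proof}

With one exception, each random step below comes with a list of requirements, every one of which fails with probability $O(e^{-L^2})$. A requirement concerns the vertices within distance $O(J)$ of some vertex, and $k^{O(1)}$ requirements are attached to each vertex. So each requirement shares variables with at most $k^{O(J)}=e^{O(L\ln L)}$ others, and the symmetric Lov\'asz Local Lemma yields an outcome meeting all of them. We signal this argument by the words \emph{we may assume}.

In the exceptional step we use the following form of the Local Lemma, see~\cite{MRbook}. If each bad event has probability at most $1/8$ and is mutually independent of all others except for some of total probability at most $1/4$, then all bad events can be avoided.

\begin{lemma}\label{shuffle}
The graph $G$ has a proper edge colouring $\varphi:E\to[k]$ such that for every vertex $v$, colour $\alpha\in[k]$ and interval $I$ of length $k^{1.1}$:
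\begin{itemize}
\item[(A1)] at most $k^{0.7}$ neighbours $u$ of $v$ with $\eta^2k/4\le|A(u)|\le 3k/4$ have $\sigma(u)\in I$;
\item[(A2)] if $v$ has $n\ge\eta^2k/10$ medium neighbours, then $\alpha$ is missing at $\eta n/2$ or more of them;
\item[(A3)] $\alpha$ is missing at no more than $2\eta k$ large neighbours of $v$.
\end{itemize}
\end{lemma}
\begin{proof}
One step of the Thorp shuffle on $2m$ positions exchanges each pair $\{i,i+m\}$ independently with probability $\frac12$ and then applies a fixed permutation. Morris~\cite{Morris} proved that its mixing time is $O(\log^4m)$. Thus for $m=\lfloor k/2\rfloor$, after $O(L^5)$ steps it is within $k^{-3}$ of uniform in total variation. If $k$ is even, we shuffle $[k]$ in this way. If $k$ is odd, we shuffle $[k-1]$ and then $[k]\smallsetminus\{1\}$. Two exactly uniform shuffles of these sets would give a uniform permutation conditioned on not sending $k$ to $1$. In both cases, therefore, an event has probability at most $O(1/k)$ larger than under the uniform distribution.

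We run these steps on any proper edge $k$-colouring. In a step, for each of the pairs of colours, we interchange the two colours on every path component of the subgraph they form, independently with probability $\frac12$. We then rename the colours by the fixed permutation. A vertex $u$ is an end of one such path for each pair with exactly one colour in $A(u)$. So $A(u)$ evolves exactly as a set under the Thorp shuffle.

Each of (A1)--(A3) is an upper bound on the number $\Phi$ of neighbours $u$ of $v$ for which $A(u)$ lies in a prescribed family. Let $\Phi_i$ be the sum over $u$ of the probabilities that the set $A(u)$ obtained after step $i$ would end in this family under the remaining random steps. Given the colouring after step $i$, we have $\Ex\Phi_{i+1}=\Phi_i$. A path has two ends, so its coin influences at most two terms of $\Phi_{i+1}$, and $k^{O(1)}$ requirements. By Lemma~\ref{conc} we may assume, step by step, that $\sqrt{\Phi_{i+1}}\le\sqrt{\Phi_i}+2L$. Finally $\sqrt\Phi\le\sqrt{\mu+C}+L^7$, where $\mu$ is the expectation of $\Phi$ for uniformly random sets of the given sizes. This gives (A3), and also (A2) if we count the medium neighbours at which $\alpha$ is present.

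For (A1), let $A$ be a uniformly random $j$-set with $\eta^2k/4\le j\le3k/4$. By Chebyshev's inequality, with probability $1-O(1/j)$ the number $n$ of pairs $\{i,i+m\}$ containing exactly one element of $A$ is at least $j/10$. Given these pairs and the rest of $A$, the sum of $A$ is a constant plus $m\cdot{\rm Bin}(n,\frac12)$. So it falls in a given interval of length $k^{1.1}$ with probability $O(k^{0.1}/\sqrt j)\le k^{-0.35}$, and $\mu\le k^{0.65}$.$~\blacksquare$
\end{proof}

We fix this colouring $\varphi$; from now on $A$ and $\sigma$ refer to it. Two adjacent vertices, neither of them small, are \emph{close} if their values of $\sigma$ differ by at most $k^{1.05}$. As in~\cite{BP}, a wide gap between degrees rules out a conflict.

\begin{observation}\label{close}
A medium vertex has at most $k^{0.7}$ close neighbours.
\end{observation}
\begin{proof}
The colours missing at a medium vertex add up to at least $\eta^2k^2/2$. Those missing at a vertex $u$ with $|A(u)|<\eta^2k/4$ add up to less than $\eta^2k^2/4$. So (A1) applies to all close neighbours.$~\blacksquare$
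\end{proof}

The last tool shall be used twice. A \emph{$D$-system} consists of a finite set $Y$ of \emph{items} and a family of subsets of $Y$, called \emph{cells}, each carrying a \emph{label}. Every item has at most four \emph{own} cells, with distinct labels, and belongs to at least one of them. Their labels are the labels of the item. We require that:
\begin{itemize}
\item[(a)] a cell has at most $D$ items, and its label is a label of each of them;
\item[(b)] if $y'$ lies in the own cell of $y$ labelled $\ell$, then $y$ lies in the own cell of $y'$ labelled $\ell$;
\item[(c)] two cells with different labels share at most $2L^2$ items.
\end{itemize}
Two distinct items related as in (b) are said to \emph{clash}. Distances between items are measured in the graph of clashes.

\begin{lemma}\label{round}
Consider a $D$-system with $\exp(L^{1/4})\le D\le2\exp(L^{1/2})$. There are independent variables $\xi_y$, $y\in Y$, determining sets $S_1\subseteq S\subseteq Y$ and $Y_1\supseteq S_1$, such that no two items of $S$ clash and the following hold.
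\begin{itemize}
\item[(i)] $\Prob(y\in S)=(1-\varepsilon)/D$ and $\Prob(y\in S_1)=\theta/D$. The event $y\in Y_1$ depends only on $\xi_y$ and has probability $2\theta/D$.
\item[(ii)] Whether $y\in S$ or $y\in S_1$ depends only on the variables of items within distance $2J$ of $y$.
\item[(iii)] Let $X_1,\ldots,X_m$, $m\le4$, be cells with distinct labels, and let the event $E_i$ be determined by $S\cap X_i$ and $S_1\cap X_i$. Then $|\Prob(\bigcap E_i)-\prod\Prob(E_i)|\le D^{-1/2}$. If the label of $X_1$ is not a label of $y$, then conditioning on $\xi_y$ changes $\Prob(E_1)$ by at most $D^{-1/2}$.
\item[(iv)] If a cell $X$ contains $\Pi D^2$ ordered pairs of distinct non-clashing items, then
$$c\Pi\le\Prob(S\cap X=\emptyset)-\big(1-(1-\varepsilon)|X|/D\big)\le L\Pi+D^{-1/3}.$$
\end{itemize}
\end{lemma}
\begin{proof}
We choose items in rounds $j=1,\ldots,J$. An item is \emph{free} in round $j$ if no item of its own cells was chosen earlier. It is \emph{proposed} with some probability $p_j(y)\le\varepsilon^{-4}/D$, and it is a \emph{contender} if it is free and proposed. A contender that clashes with no other contender is chosen if it wins a coin toss. The variable $\xi_y$ consists of $2J$ independent uniform numbers deciding the proposals and the tosses. Let $S$ be the set of chosen items, and let $S_1$ and $Y_1$ be the sets of items chosen and proposed in the first round. Then (ii) is clear.

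We first prove (iii), whatever the probabilities are, and even for events describing which items of $X_i$ are contenders or are chosen in which rounds. Call $y$ \emph{live} if one of its proposal numbers is at most $\varepsilon^{-4}/D$. To decide $E_i$, reveal the variables of $X_i$, then those of the items clashing with a revealed live item, and so on to depth $2J$.

Run these $m$ explorations on independent copies of the variables. They can be coupled with the explorations in a single copy so that all results agree, unless an item revealed by two of them is live in one. In that case there is a walk $y_1,\ldots,y_n$ of clashes from some $X_i$ to another $X_{i'}$, with $n\le4J+2$. It consists of a path of items live in one copy followed by a (possibly empty) path of items live in the other.

Write down the label of $X_i$, the labels of the successive clashes and the label of $X_{i'}$. Somewhere the label changes, say at $y_r$. Choose the items before $y_r$ starting from $X_i$, and those after it starting from $X_{i'}$, each in at most $4D$ ways. By (b) and (c), at most $32L^2$ choices remain for $y_r$. The expected number of such walks is therefore at most
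$$C\sum_{n\le4J+2}n^2L^2(4D)^{n-1}(J\varepsilon^{-4}/D)^n=D^{-1}e^{O((\ln L)^2)}\le D^{-2/3}.$$
This proves the first part of (iii). For the second part, the exploration from $X_1$ reveals $\xi_y$ only if there is a path of live items other than $y$ from $X_1$ to an own cell of $y$, and the same count applies.

Put $\varepsilon_j=(1-\theta)^{j-1}$ and $\mu_j=\theta\varepsilon_j$. We now define the probabilities inductively so that every item is chosen in round $j$ with probability exactly $\mu_j/D$. For an own cell $Z$ of $y$, let $F_Z$ be the event that no item of $Z$ was chosen before round $j$. The union bound gives $\Prob(F_Z)\ge\varepsilon_j$, so by (iii),
$$\Prob(y\mbox{ is free})=(1+o(1))\prod_Z\Prob(F_Z)\ge\varepsilon^4/2.$$
Set $p_j(y)=2\mu_j/(D\,\Prob(y\mbox{ is free}))$, which is at most $\varepsilon^{-4}/D$. Each item is now a contender with probability $2\mu_j/D$. Hence with probability at least $\Prob(F_Z)-2\mu_j\ge(1-2\theta)\Prob(F_Z)$, the event $F_Z$ holds and $Z$ contains no contender other than $y$. These events are independent of the present proposal of $y$. By (iii) again, $y$ is a contender clashing with no other contender with probability between $1.8\mu_j/D$ and $2\mu_j/D$. A coin with success probability at least $\frac12$ brings this to $\mu_j/D$, and (i) follows.

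For (iv), let $N=|S\cap X|$, so that $\Prob(N=0)=1-\Ex N+\Ex\max\{N-1,0\}$. Let $y,y'\in X$ be distinct and non-clashing. With probability at least $(\theta/D)^2(1-18\theta)$, in the first round both are proposed, both win their tosses, and no other item of $X$ or of their own cells is proposed. These events are disjoint for different pairs, which gives the lower bound.

For the upper bound, let $X_y$ be the set of items of $X\smallsetminus\{y\}$ not clashing with $y$. For all but at most one $y\in S\cap X$ there is a round $j$ in which $y$ is a contender, while some item of $X_y$ is a contender in round $j$ or earlier. The latter event has probability at most $2|X_y|/D$. Apply (iii) to it and to the events $F_Z$ for the own cells $Z$ of $y$ whose label differs from that of $X$. For given $y$ and $j$ we obtain probability at most
$$p_j(y)\Big(\frac{2|X_y|}D\prod_Z\Prob(F_Z)+D^{-1/2}\Big)\le\frac{C\mu_j}{\varepsilon_j}\cdot\frac{|X_y|}{D^2}+\varepsilon^{-4}D^{-3/2}.$$
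Summing over $y$ and $j$ gives at most $CJ\Pi+J\varepsilon^{-4}D^{-1/2}$.$~\blacksquare$
\end{proof}

By (ii), a variable $\xi_y$ influences $S$ and $S_1$ only on cells bearing $(4D)^{O(J)}=k^{o(1)}$ labels. Suppose that each term of a sum is determined by $S$ and $S_1$ on some cells, and that each label is involved in at most $r$ terms. Then Lemma~\ref{conc} applies to this sum with $rk^{o(1)}$ in place of $r$. We shall use this remark without further mention.

\section{Three additional colours suffice}
We first embed $G$ in a regular graph $G^*$ on $V\times\{0,1\}^k$. Each set $V\times\{a\}$ spans a copy of $G$ coloured by $\varphi$; these edges are \emph{real}. For $\alpha\in A(v)$, we join two copies of $v$ whose vectors differ only in coordinate $\alpha$ by a \emph{dummy} edge with $\varphi$-colour $\alpha$.

Every vertex $v$ of $G^*$ has exactly one neighbour $m_\alpha(v)$ along an edge of $\varphi$-colour $\alpha$. We write $N(v)$ for its neighbourhood in $G^*$. The sets $N(v)$ and $m_\alpha(N(v))$ are called \emph{local}. Each vertex inherits $A$, $\sigma$ and the name small, medium or large from $G$. \emph{Sums are always taken over real edges only.}

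\subsection{Darts}
A \emph{dart} is a pair $(v,\alpha)$ with $\alpha\in[k]$. It has \emph{tail} $v$, \emph{colour} $\alpha$, \emph{head} $m_\alpha(v)$ and \emph{edge} $vm_\alpha(v)$. The cells are:
\begin{itemize}
\item the darts with a given tail $v$, labelled $({\rm tail},v)$;
\item the darts with a given head $v$, labelled $({\rm head},v)$;
\item the sets $X(v,\alpha)=\{(u,\alpha):u\in N(v)\}$, labelled $\alpha$.
\end{itemize}
The own cells of $(v,\alpha)$ are those of its tail and of its head, and $X(v,\alpha)$. Cells with different labels share at most one dart.

Let $D_0=\exp(\sqrt L)$. Give each vertex an independent uniform value $\pi(v)\in\{s_1,s_2\}$. Then \emph{keep} each dart whose ends have different values of $\pi$, independently with probability $2D_0/k$. By Lemma~\ref{conc} we may assume the following.
\begin{itemize}
\item[(K1)] Every vertex has at least $k/3$ neighbours with the same value of $\pi$.
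\item[(K2)] For a $[0,1]$-valued function on a cell, its sum over the kept darts is within $D_0^{0.6}$ of $D_0/k$ times its sum over the whole cell.
\item[(K3)] In a set of at most $k$ darts, at most $3D_0$ are kept. In a family of at most $k^2$ pairs of darts, with each dart in at most two pairs, at most $D_0^3$ pairs are kept.
\end{itemize}
Here (K2) and (K3) are required only for the functions, sets and families used below. These are defined by $G^*$ and $\varphi$ alone, and there are $k^{O(1)}$ of them per vertex. For (K2) in a tail or head cell, first condition on $\pi$ at the common vertex. In $X(v,\alpha)$ every variable influences at most two terms.

The kept darts form a $D$-system with $D=D_0+D_0^{0.6}$, to which we apply Lemma~\ref{round}. For each \emph{chosen} dart $(v,\alpha)\in S$, we give $v$ the colour $x(v)=\alpha$ and recolour the edge of the dart with $\pi(v)$. Each vertex is the tail of at most one and the head of at most one chosen dart, and their edges get different colours. So we obtain a proper partial total colouring.

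Let $U$ be the set of uncoloured vertices. If $q$ is the head of a chosen dart, denote its colour by $b(q)$ and put
$$o(q)=\sigma(q)+s_1+s_2-b(q).$$
This is the present sum at $q$ provided that $q\notin U$ and both chosen darts at $q$ have real edges. Call $q$ \emph{early} if the chosen dart with head $q$ is in $S_1$. Call $q$ \emph{faulty} if it is not the tail of a chosen dart, or not the head of one, or if it is large and one of these two darts has a dummy edge.

Let $F(v)$ be the set of colours of $[k]$ not given to any vertex of $N(v)$. Let $\nu_vk^2$ be the number of ordered pairs of distinct non-adjacent vertices in $N(v)$, and put $\lambda_v=(\varepsilon+\nu_v)k$. Define $g(v,\alpha)=1/\lambda_v$ if $v\in U$ and $\alpha\in F(v)$, and $g(v,\alpha)=0$ otherwise.

A \emph{test set} is one of the following: the darts with a given head; the darts with head in a given local set; or, for a given vertex $p$, the darts of every colour $\alpha$ with head in $N(m_\alpha(p))$. A test set has at most $k$ darts with any one tail or colour.

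For a vertex $z$ and an integer $t$, let $R(z,t)$ be the multiset of the vertices $m_\gamma(w)$, where $w\in N(z)$ is early and $\gamma=o(w)+s_3-t$ belongs to $[k]\smallsetminus\{b(w)\}$.

Finally, for $b,\gamma\in[k]$ put $\omega(b,\gamma)=0.9\kappa$ if $b+\gamma-1$ is congruent modulo $k$ to an integer of absolute value at most $k/10$, and $\omega(b,\gamma)=\kappa$ otherwise. Here $\kappa=1/0.98+o(1)$ is chosen so that every row and column of $\omega$ has average $1$. For every integer $r$,
\begin{equation}\label{flat}
\sum_{b+\gamma=r}\omega(b,\gamma)\le0.9\kappa k.
\end{equation}
Indeed, either all terms equal $0.9\kappa$ or there are at most $0.9k$ of them.

\begin{claim}\label{darts}
We may assume that the following hold for all vertices $u,v,z$, colours $\alpha,\beta,b\in[k]$ and integers $t\ne t'$.
\begin{itemize}
\item[(S1)] Every local set contains between $\varepsilon k/2$ and $2\varepsilon k$ vertices of $U$, and at most $3\eta k$ faulty vertices.
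\item[(S2)] $|F(v)|\ge c\lambda_v$, and $\sum_{y\in T}g(y)\le10\varepsilon L|T|/k+k^{o(1)}$ for every test set $T$.
\item[(S3)] If $v$ is medium, at least $\eta^2k/2$ colours of $A(v)$ are not given to any real neighbour of $v$.
\item[(S4)] For at least $ck$ colours $\gamma\ne\alpha$, the vertex $p=m_\gamma(v)$ has $\pi(p)=\pi(v)$ and is the tail of a dart of $S_1$, and $p$, $m_\gamma m_\alpha(v)$ and $m_\alpha m_\gamma m_\alpha(v)$ are early. For at least $ck$ colours $\gamma$, both $m_\gamma(u)$ and $m_\beta m_\gamma(u)$ are early.
\item[(S5)] At most $2L^2$ early vertices $q\in N(u)$ have any given value of $b(q)$, or of $o(q)$.
\item[(S6)] Let $q$ range over those vertices of $N(u)$ for which $b(q)$ is defined, and put $\gamma_q=o(q)+s_3-t$. Then
$$\Big|\sum_q\omega(b,\varphi(uq))\,\omega(b(q),\varphi(uq))\,(1-\rho\mathbf 1_{q\ {\rm early}})-(1-\theta\rho)k\Big|\le2\varepsilon k,\qquad\sum_{q:\,\gamma_q\in[k]}\omega(b(q),\gamma_q)\le0.92k.$$
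\item[(S7)] At most $\eta k$ members of $R(z,t)$ are faulty, counted with multiplicity.
\item[(S8)] Let $a,a',a''\in\{-1,0,1\}$ with $(a,a')\ne(0,0)$. At most $D_0^3$ colours $\gamma$ satisfy $a\,o(m_\gamma(u))+a'o(m_\beta m_\gamma(u))+a''\gamma=t$. Also, at most $D_0^3$ edges $qq'$ with $q\in N(u)$ satisfy both $o(q)-\varphi(qq')=t$ and $o(q')-\varphi(qq')=t'$.
\end{itemize}
\end{claim}
\begin{proof}
Throughout, (K2) allows us to compute expectations in a cell as if each dart were chosen with probability $(1-\varepsilon)/k$, and put in $S_1$ with probability $\theta/k$. The error is $O(D_0^{-0.4})$, which is smaller than any fixed power of $\varepsilon$.

The darts of a tail or head cell clash pairwise. So $\Prob(v\in U)=(1+o(1))\varepsilon$, and a vertex is faulty with probability at most $(2+o(1))\eta$. Lemma~\ref{conc} gives (S1).

Two darts of $X(v,\alpha)$ clash exactly when their tails are adjacent. Apply (K2) to the sets $\{(u',\alpha):u'\in N(v)\smallsetminus(N(u)\cup\{u\})\}$, and to the function assigning to $(u,\alpha)$ the size of this set divided by $k$. It follows that $\Pi=\nu_v+O(D_0^{-0.4})$ for this cell. By Lemma~\ref{round}(iv),
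$$\varepsilon/2+c\nu_v\le\Prob(\alpha\in F(v))\le2\varepsilon+L\nu_v.$$
Thus $\Ex|F(v)|\ge c\lambda_v$, and Lemma~\ref{round}(iii) gives $\Ex g(v,\alpha)\le5\varepsilon L/k$. In a test set each label is involved in at most $k$ terms, and these are at most $1/(\varepsilon k)$. Lemma~\ref{conc} gives (S2).

By the union bound, a given colour avoids the real neighbours of a medium vertex with probability at least $(1-o(1))\eta$. This yields (S3). Each event in (S4) asks $S_1$ to meet at most four tail or head cells, so by Lemma~\ref{round}(iii) it has probability at least $c$. Every label is involved for at most three colours $\gamma$, and (S4) follows using (K1).

A given value of $b(q)$ or $o(q)$ specifies at most one dart with head $q$. By (K3), at most $3D_0$ of these darts are kept as $q$ ranges over $N(u)$. The expected number of them in $Y_1$ is below $1$, which gives (S5).

The first sum in (S6) has expectation $(1-\varepsilon-\theta\rho+o(\varepsilon))k$, since the rows and columns of $\omega$ average to $1$. In the second sum, $b(q)+\gamma_q$ does not depend on $b(q)$. So (\ref{flat}) bounds its expectation by $(0.9\kappa+o(1))k$. Each term of either sum depends on a single head cell, so both sums are concentrated.

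Property (S8) follows from (K3) alone. If one of $a,a'$ is zero, the equation specifies at most one dart for each $\gamma$. Otherwise it specifies at most $k$ pairs of darts for each $\gamma$, and a dart lies in at most two pairs overall. In the last statement, each of the $k^2$ edges specifies at most one pair of darts, and either dart of the pair determines the edge.

For (S7), consider the at most $Dk$ kept darts $y$ with head $w\in N(z)$. Each of them determines the member $u(y)$, if any, that $w$ would contribute to $R(z,t)$, and $u(y)$ is not an end of $y$. By the second part of Lemma~\ref{round}(iii),
$$\Prob(y\in Y_1\mbox{ and }u(y)\mbox{ is faulty})\le(2\theta/D)\cdot3\eta.$$
By (K3), any vertex equals $u(y)$ for at most $3D_0$ darts $y$. Lemma~\ref{conc} gives (S7).$~\blacksquare$
\end{proof}

\subsection{The remaining vertex colours}
\begin{claim}\label{complete}
The colouring $x$ extends to a proper vertex colouring of $G^*$ with $x(v)\in F(v)\cup\{\pi(v)\}$ for $v\in U$, so that the following holds. Call a dart $(v,x(v))$ with $v\in U$ and $x(v)\in[k]$ \emph{prescribed}. Then every vertex is the head of at most $k^{0.01}$ prescribed darts, and every test set contains at most $\varepsilon L^{13}k$ of them.
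\end{claim}
\begin{proof}
Put $\tau=L^{-4}$ and $n_i=\varepsilon k(1-\tau)^{i-1}$. Let $m$ be the first index with $n_m\le L^8$, so $m\le L^5+1$. Give each $v\in U$ an independent \emph{level} in $[m]$, which is at least $i$ with probability $(1-\tau)^{i-1}$. For $v$ of level $i$ put $h(v)=\varepsilon k/n_i$. Then $\Ex h(v)\le m\tau+1\le2L$.

By (S1) we may assume that each vertex has at least $n_i/4$ neighbours of level at least $i$, at most $4\tau n_i$ neighbours of level $i$ for $i<m$, and at most $4L^8$ neighbours of level $m$. For a test set $T$ let
$$t_v=\min\Big\{5L^8,\ L^{8.5}h(v)\sum_{\alpha:(v,\alpha)\in T}g(v,\alpha)\Big\}.$$
We may also assume that $\sum_vt_v\le4L^{9.5}\sum_{y\in T}g(y)+10L^{10}$.

We colour the levels in increasing order. The current \emph{list} of $v$ is $F(v)\cup\{\pi(v)\}$ without the colours of its coloured neighbours. As $[k]\cup\{\pi(v)\}$ has $k+1$ elements, the list is longer than the number of uncoloured neighbours of $v$. When level $i$ is reached, the list of a vertex $v$ of this level thus has at least $\max\{n_i/4,|F(v)|-2\varepsilon k\}$ colours. By (S2) this is at least $c\lambda_v/h(v)$.

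If $i<m$, each vertex of level $i$ samples $\lceil L^2\rceil$ colours from its list, uniformly and independently. The samples of its neighbours cover a fraction $O(L^{-2})$ of this list. So we may assume that each vertex has a sample drawn by no neighbour, and we give it this colour.

If $i=m$, each vertex samples a uniformly random set of $\lfloor4L^8\rfloor+1$ colours from its list, or the whole list if it is shorter. We colour this level greedily from the samples.

In both cases the expected number of samples $\alpha$ of $v$ with $(v,\alpha)\in T$ is at most $t_v$. At each level we may thus assume that the total number of such samples is at most $2\sum t_v+10L^{10}$, where the sum runs over this level. Altogether $T$ contains at most $L^{10}\sum_{y\in T}g(y)+L^{16}$ prescribed darts, and (S2) completes the proof.$~\blacksquare$
\end{proof}

The only defect of the present total colouring is that the edge of a prescribed dart has the same colour as its tail. If this edge is dummy, we delete it. A prescribed dart with a real edge is called a \emph{task}.

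\subsection{Switching}
For a vertex $p$, let $Q(p)$ be the set of early vertices $u$ adjacent to $m_{b(u)}(p)$. For a vertex $z$ and an integer $t$, let $Q(z,t)$ be the multiset union, over the early vertices $p\in N(z)$, of the sets $\{u\in Q(p):b(u)=o(p)+s_3-t\}$. By (S5) and (S8), each of $Q(p)$, $Q(z,t)$ and $R(z,t)$ has at most $2L^2k$ members, with multiplicities at most $D_0^3$.

\begin{claim}\label{switch}
The remaining edges of $G^*$ can be recoloured so that, together with $x$, they form a proper total colouring $f$ with colours in $[k+3]$, and the following hold for some set $W$ of early vertices.
\begin{itemize}
\item[(W1)] The colour $s_3$ appears only at vertices of $W$. For $u\in W$, the colour $b(u)$ appears neither on $u$ nor on its edges.
\item[(W2)] Every edge that is deleted or has $f\neq\varphi$ is the edge of a chosen dart or has an end in $U\cup W$. Each vertex meets at most $k^{0.02}$ such edges.
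\item[(W3)] Every large vertex $q\notin W$ that is not faulty has sum $o(q)$.
\item[(W4)] Every local set, and each of $Q(p)$, $Q(z,t)$ and $R(z,t)$, has at most $\varepsilon L^{19}k$ members in $W$.
\end{itemize}
\end{claim}
\begin{proof}
Call an edge \emph{marked} if it is the edge of a chosen or prescribed dart. Consider a task $(v,\alpha)$ with head $w$. For $\gamma$ as in the first part of (S4), let
$$p=m_\gamma(v),\qquad z=m_\gamma(w),\qquad z'=m_\alpha(z),$$
and let $p'$ be the head of the chosen dart with tail $p$. All four vertices are early. We call $\gamma$ an \emph{option} if moreover:
\begin{itemize}
\item none of $p,z,z'$ lies in $U$ or is the head of a prescribed dart;
\item the edges $vp$, $wz$, $zz'$ are unmarked, and $wz$ is real if $w$ is large;
\item $p'\notin\{z,z'\}$.
\end{itemize}
By (S1) and Claim~\ref{complete}, the first condition excludes $O(\varepsilon L^{13}k)$ colours. Once it holds, at most four colours make $vp$ or $wz$ marked, and at most $\eta k$ make $wz$ dummy when $w$ is large. Any other violation requires one of four darts determined by $\gamma$ to be kept, which by (K3) excludes $O(D_0)$ colours. So every task has at least $ck$ options. The \emph{support} of an option is $\{p,p',z,z'\}$.

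To perform an option, recolour $pp'$ with $s_3$ and $vp$ with $\pi(v)=\pi(p)$. Unless $z'=p$, recolour also $zz'$ with $s_3$. The component of $vw$ in the colours $\alpha,\gamma$ is now the path $vwz$, or $vwzp$ if $z'=p$. Interchange the two colours on this path.

The colour $\alpha$ disappears from the edges at $v$. The colour $\pi(v)$ was absent at $v$, and no vertex gains a colour of $[k]$ that was not on its edges before. No new clash with $x$ arises, since $vp$, $wz$ and $zz'$ were unmarked. At $w$ two edges have merely exchanged colours, so if $w$ is large, this exchange does not affect its sum.

Options of different tasks with disjoint supports involve disjoint sets of edges. Indeed, $vw$ belongs to its task and $pp'$ is determined by $p$. Each of the unmarked edges $vp$, $wz$, $zz'$ has an end in the support that is not an end of any task. Such options can therefore be performed simultaneously. If $W$ is the union of their supports, then (W1)--(W3) hold.

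It remains to select the options. A given vertex $q$ plays the role of $p$ for at most $2\varepsilon k$ pairs of a task and an option, by (S1), and likewise the role of $p'$. It plays the role of $z$ only for tasks with head in $N(q)$, and that of $z'$ only for tasks $(v,\alpha)$ with head in $N(m_\alpha(q))$. By Claim~\ref{complete}, $q$ thus lies in $O(\varepsilon L^{13}k)$ supports.

Let every task sample $\lceil L^3\rceil$ of its options, uniformly and independently. The expected number of sampled supports containing $q$ is $O(\varepsilon L^{16})$. By Lemma~\ref{conc}, we may assume that the sampled supports cover at most $\varepsilon L^{19}k$ members of each multiset in (W4).

Fix a task. Each vertex lies in at most four of its supports. So by the same estimate, with probability $1-O(e^{-L^2})$ the samples of the other tasks meet fewer than half of these supports. In that case all its own samples are met with probability at most $2^{-L^3}$. Hence we may also assume that every task has a sampled option whose support avoids the samples of all other tasks. We perform these options.$~\blacksquare$
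\end{proof}

\subsection{Large vertices}
Call a vertex \emph{regular} if it is neither faulty nor in $W$. By (S1) and (W4), a local set contains at most $4\eta k$ other vertices. A \emph{candidate} is a regular early vertex.

We first prepare a list of possible repairs for each large vertex $u$. Put $\beta=b(u)$ if $u\in W$, and $\beta=s_3$ otherwise, so that $\beta$ is absent at $u$. For $\gamma\in[k]$ let $w=m_\gamma(u)$. The \emph{repair} $\gamma$ recolours $uw$ with $\beta$. If $\beta\ne s_3$, it also recolours $ww'$ with $s_3$, where $w'=m_\beta(w)$. If $\beta=s_3$, all references to $w'$ below are to be ignored. Denoting the sum at $u$ under $f$ by $\Sigma(u)$, we define the \emph{new sums} of $u$, $w$ and $w'$ to be, respectively,
$$\Sigma(u)+\beta-\gamma,\qquad o(w)+s_3-\gamma,\qquad o(w')+s_3-\beta.$$
The list $\mathcal L(u)$ initially consists of those $\gamma$ for which:
\begin{itemize}
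\item $w$ and $w'$ are candidates, and $f=\varphi$ on $uw$ and $ww'$;
\item $uw$ is real, and $ww'$ is real if $w$ is large;
\item the three new sums, $o(w)$ and $o(w')$ are pairwise distinct.
\end{itemize}
A dummy edge joins two copies of one vertex, so the new sums are the true results of the repair at those of $u,w,w'$ that are large.

By (S4), at least $ck$ colours make $w$ and $w'$ early. The other conditions exclude $O(\eta k)$ colours, by (W2), (K3), (A3) and (S8). So $|\mathcal L(u)|\ge ck$. By (S8), any integer occurs among the five numbers above for $O(D_0^3)$ colours $\gamma$. We shall shorten these lists twice.

\begin{claim}\label{matching}
There are a set $H$ of candidates, called \emph{helpers}, and a matching $M$ on the regular vertices outside $H$ with the following properties after $M$ is recoloured with $s_3$. Call a large vertex \emph{settled} if it lies in $H\cup V(M)$, and \emph{unsettled} otherwise.
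\begin{itemize}
\item[(M1)] Settled vertices joined by a real edge have different sums.
\item[(M2)] For every large $u$, at least $c\rho^2k$ colours $\gamma\in\mathcal L(u)$ are \emph{valid}. This means that $w,w'\in H$, and that for each large vertex among $u,w,w'$ its new sum differs from the sums of all its settled real neighbours.
\item[(M3)] Each $N(z)$ and each $R(z,t)$ has $O(\eta k)$ unsettled members.
\end{itemize}
\end{claim}
\begin{proof}
\emph{Activate} each candidate independently with probability $2\rho$. An integer $t$ is \emph{blocked} at a large vertex $u$ if some activated large real neighbour $q$ of $u$ has $o(q)=t$. Nothing is blocked at other vertices. By (S5), $t$ is blocked at $u$ with probability at most $4\rho L^2=o(1)$.

An activated vertex $q$ becomes a helper if $o(q)$ is not blocked at $q$ and $q$ wins an independent coin toss. The coin is chosen so that $\Prob(q\in H)=\rho$ for every candidate. The events ``$q\in H$'' and ``$t$ is blocked at $u$'' depend only on the candidates whose value of $o$ is $o(q)$ and $t$, respectively. So events concerning different values are independent.

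For an edge $e=uv$ with regular ends, put $t_u(e)=o(u)+s_3-\varphi(e)$, and define $t_v(e)$ likewise. Call $e$ an \emph{item} if it is not the edge of a chosen dart, it is real whenever it has a large end, and $o(u),o(v),t_u(e),t_v(e)$ are pairwise distinct. By (S8), all but $O(\eta k)$ edges at a regular vertex are items.

Let $P_u(e)=1-o(1)$ be the probability that $t_u(e)$ is not blocked at $u$. The \emph{weight} of an item $e=uv$ is
$$\frac{1-\eta}{(1-\theta\rho)k}\cdot\frac{\omega(b(u),\varphi(e))\,\omega(b(v),\varphi(e))}{P_u(e)P_v(e)}$$
if $u,v\notin H$ and neither $t_u(e)$ is blocked at $u$ nor $t_v(e)$ at $v$. Otherwise the weight is $0$.

The cell of a regular vertex $u$ consists of the items at $u$ and is labelled $u$. For large $z$, the cell $X'(z,t)$ consists of the items $e$ having a large end $q$ that is a real neighbour of $z$ and satisfies $t_q(e)=t$; it is labelled $t$. The own cells of $e$ are the cells of its two ends, and $X'(u,t_u(e))$ for each large end $u$. Condition (b) clearly holds. By (S8), cells with different labels share $O(D_0^3)$ items.

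By the second part of (S6), each $X'(z,t)$ has weight at most $0.92\kappa+o(1)<0.95$. Next fix a regular vertex $u$ and condition on all the variables of candidates with value $o(u)$, so that $u\notin H$. By the first part of (S6), the expected weight of the cell of $u$ is then between $1-C\eta$ and $1-\eta+3\varepsilon$. By (S8), every other variable influences $O(D_0^3)$ of its items. So we may assume that the cell of every regular $u\notin H$ has weight between $1-C\eta$ and $1-\eta/2$.

Now delete from $\mathcal L(u)$ each $\gamma$ for which $w$ or $w'$ is not a helper, or one of the new sums is blocked at its vertex. A colour survives with probability at least $\rho^2/2$, and each variable influences $O(D_0^3)$ colours. So we may also assume that at least $c\rho^2k$ colours remain in every list.

Let $D'=\exp(L^{1/4})$, and keep each item independently with probability $D'$ times its weight. This probability is at most $2D'/k$. We may assume the following: the cell of each regular $u\notin H$ retains between $(1-C\eta)D'$ and $D'$ items; each $X'(z,t)$ retains at most $0.96D'$ items; and cells with different labels share at most $2L^2$ kept items. We have obtained a $D'$-system, and we let $M$ be the set $S$ given for it by Lemma~\ref{round}.

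The set $M$ is a matching. By (W3), a large helper $q$ has sum $o(q)$, and a large end $u$ of $e\in M$ has sum $t_u(e)$. Thus (M1) follows from the definitions of helpers, items, weights and clashes.

Delete from $\mathcal L(u)$ each $\gamma$ for which $M$ meets one of the cells $X'(q,t)$, where $q\in\{u,w,w'\}$ is large and $t$ is its new sum. The colours that remain are valid. The at most three cells involved have distinct labels, and $M$ avoids each with probability at least $0.04$. By Lemma~\ref{round}(iii), $\gamma$ survives with probability at least $c$. Each label is involved for $O(D_0^3)$ colours, so we may assume (M2).

Finally, a regular vertex outside $H$ is missed by $M$ with probability $O(\eta)$. So we may assume that each $N(z)$ and $R(z,t)$ has $O(\eta k)$ such missed members. Together with (S1), (S7) and (W4), this gives (M3).$~\blacksquare$
\end{proof}

\begin{claim}\label{repair}
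One can perform a valid repair at every unsettled vertex so that the total colouring stays proper and large vertices joined by a real edge have different sums.
\end{claim}
\begin{proof}
Two repairs at different vertices \emph{interfere} if they use a common helper, or if they give equal new sums to two large vertices joined by a real edge. A helper is not unsettled and has no edge coloured $s_3$. Hence pairwise non-interfering valid repairs can be performed simultaneously, and by (M1) and (M2) they achieve our goal.

A helper $p$ plays the role of $w$ in $O(\eta k)$ repairs at unsettled vertices, by (M3). It plays the role of $w'$ only in repairs at vertices of $W\cap Q(p)$, once for each, hence in at most $\eta k$ repairs by (W4).

Next fix a vertex $z$ and an integer $t$, and count the repairs giving the new sum $t$ to a neighbour of $z$. There are three cases, according to the role of this neighbour.
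\begin{itemize}
\item It is the unsettled vertex $u$. Different repairs at $u$ give it different sums, so there are $O(\eta k)$ such repairs by (M3).
\item It is $w$. Then $\gamma=o(w)+s_3-t$, and $u$ is the member of $R(z,t)$ contributed by $w$. There are again $O(\eta k)$ such repairs by (M3).
\item It is $w'$. Then $u\in W\cap Q(w')$ and $b(u)=o(w')+s_3-t$. So these repairs correspond to members of $Q(z,t)$ lying in $W$, and there are at most $\eta k$ of them by (W4).
\end{itemize}
Thus each valid repair interferes with $O(\eta k)$ others.

Let every unsettled vertex choose one of its at least $c\rho^2k$ valid repairs, uniformly and independently. For each interfering pair consider the bad event that both repairs are chosen. The bad events involving a given vertex have total probability $O(\eta/\rho^2)=O(1/L)$. By the second form of the Local Lemma, all of them can be avoided.$~\blacksquare$
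\end{proof}

\subsection{Medium and small vertices}
We now discard all dummy edges and retain one copy of $G$. At each vertex at most $k^{0.02}+3$ edges differ from $\varphi$.

\begin{claim}\label{medium}
Without changing the sums of large vertices, the total colouring can be modified so that it stays proper and each medium vertex has a sum different from those of its medium and large neighbours.
\end{claim}
\begin{proof}
Call a medium vertex \emph{rich} if it has at least $\eta^2k/10$ medium neighbours, and \emph{poor} otherwise. Let $u$ be rich, with $n$ medium neighbours $q$. By (A2), $\sum_q|A(u)\cap A(q)|\ge|A(u)|\eta n/2$. So at least $\eta n/4$ of them satisfy $|A(u)\cap A(q)|\ge\eta|A(u)|/4\ge\eta^2k/4$. By Observation~\ref{close}, at least $\eta^3k/50$ of these are not close to $u$. By Hall's theorem, we can assign to every rich vertex one such neighbour as its \emph{partner}, using no vertex more than $\lceil50\eta^{-3}\rceil$ times.

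We shall recolour only edges joining rich vertices to their partners, and poor vertices. So at all times at most $k^{0.03}$ edges at a vertex differ from $\varphi$, and the sum at any vertex $v$ is within $k^{1.04}$ of $\sigma(v)$. In particular, adjacent vertices that are not small can have equal sums only if they are close.

Process the medium vertices one by one. If $u$ is rich with partner $q$, start with the list $A(u)\cap A(q)$ for the edge $uq$. Delete the at most $2k^{0.03}+2$ colours now present at $u$ or $q$. Then delete the at most $k^{0.7}$ colours that would give $q$ the sum of a close neighbour. More than $k^{0.7}$ colours remain, and they give $u$ distinct sums. So one of them separates $u$ from all its close neighbours, and we use it on $uq$.

If $u$ is poor, start with the $\eta^2k/2$ colours provided by (S3) as a list for the vertex $u$. Delete the colours now on its edges, on its at most $2\varepsilon k$ neighbours in $U$, and on its medium neighbours. Again more than $k^{0.7}$ colours remain, and we recolour $u$ with one that separates it from its close neighbours.

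Each step leaves every vertex whose sum it changes separated from all its close neighbours. So no step undoes an earlier one.$~\blacksquare$
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
By Claims~\ref{repair} and~\ref{medium}, the graph $G$ has a proper total colouring with colours in $[k+3]$ in which every pair of adjacent vertices with equal sums includes a small vertex. We recolour the small vertices one at a time. For a small vertex $v$ we must avoid the colours of its edges, the colours of its neighbours, and the colours that would give $v$ the sum of a neighbour. This excludes at most $3d(v)<k$ colours, and the change affects no other sum. In the end all adjacent vertices have different sums, so $\chi''_\Sigma(G)\le k+3=\chi'(G)+3$.$~\blacksquare$

\end{document}
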